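\documentclass{amsart}
\usepackage{amssymb}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\numberwithin{equation}{section}
\newcommand{\les}{\lesssim}
\newcommand{\pa}{\partial}
\newcommand{\R}{\mathbb R}
\newcommand{\cA}{\mathcal A}
\newcommand{\cY}{\mathcal Y}
\newcommand{\cX}{\mathcal X}
\newcommand{\cL}{\mathcal L}
\newcommand{\cE}{\mathcal E}
\newcommand{\cF}{\mathcal F}
\newcommand{\hh}{\mathfrak h}
\newcommand{\bW}{\mathbf W}
\newcommand{\bw}{\mathbf w}
\newcommand{\bz}{\mathbf z}
\newcommand{\bn}{\mathbf n}
\newcommand{\bq}{\mathbf q}
\newcommand{\bV}{\mathbf V}
\newcommand{\ep}{\varepsilon}
\newcommand{\de}{\delta}
\newcommand{\la}{\lambda}
\newcommand{\av}[1]{\langle #1\rangle}
\DeclareMathOperator{\ad}{ad}
\DeclareMathOperator{\Ad}{Ad}
\DeclareMathOperator{\dv}{div}

\begin{document}
\title[Unbounded Sobolev norms for Yang--Mills fields]{Unbounded Sobolev norms for the Yang--Mills equations in Minkowski space}
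\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\section{Introduction}

This paper concerns the long time behavior of smooth, finite energy solutions of the Yang--Mills equations
\begin{equation}\label{YM}
D^\mu F_{\mu\nu}=0
\end{equation}
in Minkowski space $\R^{3+1}$. Here $D=\pa+[\cA,\cdot\,]$ is a connection with values in the Lie algebra $\mathfrak g$ of a compact group, and $F$ is its curvature. We prove that, whenever $\mathfrak g$ is non-abelian, a generic solution satisfies
\begin{equation}\label{growth}
\limsup_{t\to\pm\infty}\|F(t)\|_{\dot H^s_A}=\infty\qquad\text{for every }s>0 .
\end{equation}
The norms are the gauge invariant Sobolev norms, and generic is meant in the sense of Baire. Such solutions therefore arise from arbitrarily small data. For abelian $\mathfrak g$ all these norms are conserved.

Solutions of \eqref{YM} remain smooth for all time. This was proved by Eardley and Moncrief \cite{EM}, and extended to finite energy data in \cite{KM}, \cite{Oh} and to curved space-times in \cite{CS}. Klainerman and Rodnianski \cite{KR} gave a gauge independent proof based on their Kirchhoff--Sobolev parametrix. They use the flux of energy through null cones to bound the curvature over a time step which depends only on the energy. The step is then iterated, and the resulting bounds deteriorate with time.

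One would like to know whether the deterioration is real. There are reasons to expect that dispersion prevents it. The local energy of every finite energy solution tends to zero \cite{GS}. For data in weighted energy spaces with weight $|x|^{1+}$, Wei, Yang and Yu \cite{WYY} used the parametrix of \cite{KR} to prove pointwise decay. In high dimensions, small data in the critical Sobolev space lead to uniform bounds for all higher norms \cite{KS}. On the other hand, numerical simulations of fields which fill space, and so cannot disperse, show a cascade of energy to high frequencies \cite{KuM}.

The existence of orbits satisfying \eqref{growth} is a well known problem for Hamiltonian equations on compact domains, see Bourgain \cite{B}. For the cubic Schr\"odinger equation, arbitrarily large finite growth on $\mathbb T^2$ was found in \cite{CKSTT}, and unbounded orbits on $\R\times\mathbb T^2$ in \cite{HPTV}. For the integrable, non-dispersive Szeg\H o equation they exist on the line \cite{P} and are generic on the circle \cite{GG}. We know of no earlier result of this type for \eqref{YM}.

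Our results, stated precisely in section \ref{statement}, are the following.
\begin{enumerate}
\item At any prescribed energy, however small, there are solutions which start at frequency $O(1)$ and later carry almost all their energy at frequencies as high as we wish. Thus no unweighted Sobolev norm of $\nabla A$ and $E$ at time zero controls any positive Sobolev norm of $F$ uniformly in time.
\item The data for which \eqref{growth} holds contain a dense $G_\de$ subset of the space of smooth finite energy data.
\end{enumerate}

The difficulty is that \eqref{YM} is energy subcritical. A wave whose frequency is much larger than its energy is almost linear, and normally disperses before it can interact with itself. We get around this by letting a pulse collide with a long wave train moving in the opposite direction. There are three steps.

First, we choose a non-abelian plane wave in which two color components of the pulse acquire effective masses in the ratio $1:2$. They then travel together and interact through a resonant quadratic term. This interaction doubles the frequency of a pulse of any energy, and it can be repeated (section \ref{doubling}).

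Second, the plane wave, which has infinite energy, can be replaced in the region occupied by the pulse by the mean field of a rapidly oscillating beam of finite energy (section \ref{beam}).

Third, a boost followed by a dilation leaves the energy and the frequency of the pulse essentially unchanged, while it makes those of the opposing beam as small as we like (section \ref{transfer}).

Several ingredients are classical. Non-abelian plane waves are due to Coleman \cite{C}, the mass shift in a plane wave goes back to Volkov \cite{V}, and the null plane formalism is that of \cite{KoS}. The two-color ansatz is the one used in \cite{MST}. The explicit solution for second harmonic generation comes from \cite{ABDP}, and our expansion of the pulse follows the pattern of diffractive geometric optics \cite{DJMR}. That oscillations create an effective null source is the backreaction effect, see \cite{HL} for the Einstein equations and \cite{S} for the Maxwell--Klein--Gordon equations. The passage from long time instability to generic growth by Baire's theorem is due to Hani \cite{H}, see also \cite{GG}.

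\section{Basic definitions and main results}

From now on $\mathfrak g$ is non-abelian. It contains a copy of $\mathfrak{su}(2)$ with a basis $T_1,T_2,T_3$ such that $[T_1,T_2]=T_3$, and cyclically. We normalize the invariant scalar product so that this basis is orthonormal. Sections \ref{doubling}--\ref{transfer} take place in this subalgebra.

\subsection{Initial data}
Let $\cX$ be the set of pairs $(A,E)$ of $\mathfrak g$-valued one-forms on $\R^3$ which satisfy the constraint $D^jE_j=0$ and
\[
\|(A,E)\|_m:=\|A\|_{L^3}+\|\nabla A\|_{H^m}+\|E\|_{H^m}<\infty\qquad\text{for all }m .
\]
It is a closed subset of a Fr\'echet space, hence a complete metric space. We use the global existence theorem in the following form, see \cite{EM}, \cite{KM} and, for this class of data, \cite{Oh}.

\emph{Each element of $\cX$ generates a unique global smooth solution of \eqref{YM} in the temporal gauge. The curve $t\mapsto(A(t),E(t))$ is continuous in $\cX$, and $\|F(t)\|_{L^2}$ is constant.}

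Here $F(t)=(E,H)$ is the pair formed by the electric and magnetic fields.

\begin{lemma}\label{constraint}
Suppose that all the norms $\|(A,E)\|_m$ are finite and that $d=D^jE_j$ lies in $L^{6/5}$. Then there is $E'$ such that $(A,E+E')\in\cX$ and, for $m\ge2$,
\[
\|E'\|_{H^m}\le C\big(m,\|(A,0)\|_m\big)\big(\|d\|_{L^{6/5}}+\|d\|_{H^m}\big).
\]
\end{lemma}

\begin{proof}
The Kato and Sobolev inequalities give $\|\chi\|_{L^6}\les\|D\chi\|_{L^2}$. By the Riesz theorem we can solve $D^jD_j\chi=-d$ with $\|\chi\|_{L^6}+\|D\chi\|_{L^2}\les\|d\|_{L^{6/5}}$. Since $A\in L^3$, this bounds $\nabla\chi$ in $L^2$. Higher derivatives are estimated inductively from
\[
\Delta\chi=-d-2[A^j,\pa_j\chi]-[\dv A,\chi]-[A^j,[A_j,\chi]].
\]
Take $E'=D\chi$.
\end{proof}

\subsection{Gauge invariant frequency}
At a fixed time let $\Delta_A=D^jD_j$, and set $\|F\|_{\dot H^s_A}=\|(-\Delta_A)^{s/2}F\|_{L^2}$. Thus $\|F\|_{\dot H^1_A}=\|DF\|_{L^2}$. Let $P_{>\mu}$ and $P_{\le\mu}$ be the spectral projections of $(-\Delta_A)^{1/2}$. We measure the part of $F$ above frequency $R$ by
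\begin{equation}\label{defh}
\hh_R(t)=\sup_{\mathcal Z}\ \frac{\av{F(t),D^j\mathcal Z_j}_{L^2}}{\|D^j\mathcal Z_j\|_{L^2}+R\|\mathcal Z\|_{L^2}},
\end{equation}
where $\mathcal Z=(\mathcal Z_1,\mathcal Z_2,\mathcal Z_3)\neq0$ consists of test functions with values in $\mathfrak g^6$. This quantity is gauge invariant. If we split $F$ at frequency $\mu$ and integrate by parts in the low part, we get
\[
\hh_R\le\max\big(\|P_{>\mu}F\|_{L^2},\ R^{-1}\|DP_{\le\mu}F\|_{L^2}\big).
\]
The choices $\mu=R$ and $\mu=R/2$ give
\begin{gather}
R^s\hh_R\le\|F\|_{\dot H^s_A}\qquad\text{for }0<s\le1,\label{hs}\\
\hh_R\le\|P_{>R/2}F\|_{L^2}\qquad\text{if }\hh_R>\tfrac12\|F\|_{L^2}.\notag
\end{gather}

\subsection{Null coordinates}
Let $(t,\tilde x^1,\tilde x^2,z)$ be inertial coordinates. For $\la\ge1$ define $(u,v,x^1,x^2)$ by
\begin{equation}\label{coord}
t=\frac{u+\la^2v}{\sqrt2},\qquad z=\frac{\la^2v-u}{\sqrt2},\qquad\tilde x=\la x .
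\end{equation}
The Minkowski metric is $\la^2(-2\,du\,dv+dx^2)$. We may drop the constant factor, so that \eqref{YM} does not involve $\la$ in these coordinates. The indices $a,c$ take the values $1,2$, and the subscript $\perp$ denotes the corresponding components.

For any connection with $\cA_u=0$ we write
\[
\alpha_a=F_{ua}=\pa_u\cA_a,\qquad\rho=F_{uv}=\pa_u\cA_v,\qquad\sigma=F_{12},\qquad\psi=(\rho,\sigma),
\]
and $\cY_\nu=D^\mu F_{\mu\nu}$. Let $D^*=(-D_2,D_1)$. The Bianchi identities give $\pa_u\sigma=D^*\!\cdot\alpha$ and
\begin{equation}\label{null}
\begin{gathered}
\cY_u=\pa_u\rho-D\cdot\alpha,\qquad \cY_\perp=-2D_v\alpha+D\rho+D^*\sigma,\\
\cY_v=-D_v\rho+D^aF_{av}.
\end{gathered}
\end{equation}
Every connection satisfies $D^\nu\cY_\nu=0$, that is,
\begin{equation}\label{noether}
\pa_u\cY_v=-D_v\cY_u+D^a\cY_a .
\end{equation}

Now let $\cA$ be a solution of \eqref{YM} and $\bar\cA$ any connection, with $\cA_u=\bar\cA_u=0$. Put $r=\cA-\bar\cA$, $\dot\alpha=\alpha-\bar\alpha$, and so on. Then $\pa_ur_\perp=\dot\alpha$ and $\pa_ur_v=\dot\rho$. With $D$ the derivative of $\cA$,
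\begin{equation}\label{diff}
\begin{aligned}
2D_v\dot\alpha-D\dot\rho-D^*\dot\sigma&=-2[r_v,\bar\alpha]+[r_\perp,\bar\rho]+[r_\perp^*,\bar\sigma]+\bar\cY_\perp,\\
\pa_u\dot\rho-D\cdot\dot\alpha&=[r^a,\bar\alpha_a]-\bar\cY_u,\\
\pa_u\dot\sigma-D^*\!\cdot\dot\alpha&=[r^{*a},\bar\alpha_a].
\end{aligned}
\end{equation}
The left sides, paired with $(\dot\alpha,\dot\rho,\dot\sigma)$, give $\pa_v|\dot\alpha|^2+\frac12\pa_u|\dot\psi|^2$ up to a divergence in $x$.

Let
\[
\Omega=\{0\le u\le U,\ 0\le v+\la^{-2}u\le V\},\qquad \la^2V\ge U .
\]
This region lies between the slices $\Sigma_0=\{t=0\}$ and $\Sigma_T=\{t=T\}$, where $T=\la^2V/\sqrt2$.

\begin{lemma}\label{compare}
Assume that $\bar\cY_u=0$ in $\Omega$, that $r=0$ on $\Sigma_0\cap\Omega$, and that $r$ and $\pa_ur$ are bounded with values in $H^1_x$. Then
\begin{multline*}
\int_{\Sigma_T\cap\Omega}|\dot\alpha|^2\,du\,dx+\int_\Omega|\dot\psi|^2
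\le C\Big(\int_{\Sigma_0\cap\Omega}(|\dot\alpha|^2+|\dot\psi|^2)\,du\,dx\\
+\int_{\{u=0\}\cap\Omega}(|r|^2+|\dot\psi|^2)\,dv\,dx+\|\bar\cY_\perp\|^2_{L^1_vL^2_{u,x}}\Big),
\end{multline*}
where $C$ depends only on upper bounds for $U$, $V$, $\|\bar\alpha\|_{L^\infty}$ and $\|\bar\psi\|_{L^2_vL^\infty_{u,x}}$.
\end{lemma}

\begin{proof}
Let $\mathsf a(v)$ and $\mathsf p(v)$ be the $L^2_{u,x}$ norms of $\dot\alpha$ and $\dot\psi$ on a section of $\Omega$. Let $r_0(v)$ be the $L^2_x$ norm of $r$ at the left end of the section. Integration in $u$ gives $\|r_\perp\|_{L^2}\les r_0+\mathsf a$ and $\|r_v\|_{L^2}\les r_0+\mathsf p$.

Pair \eqref{diff} with $e^{-u}(\dot\alpha,\dot\psi)$ and integrate over $\Omega\cap\{v\le v'\}$. The outgoing boundary terms are nonnegative, and the weight produces a positive multiple of $\int\mathsf p^2dv$. On each section the right sides contribute at most a constant times
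\[
(r_0+\mathsf p)\mathsf a+(r_0+\mathsf a)\big(\mathsf p+\|\bar\psi(v)\|_{L^\infty}\mathsf a\big)+\|\bar\cY_\perp(v)\|_{L^2}\,\mathsf a .
\]
We absorb $\mathsf p$ by Young's inequality and apply Gronwall's lemma.
\end{proof}

\subsection{Statement of the results}\label{statement}

\begin{theorem}\label{thm1}
For each $m$ there is a constant $C_m$ with the following property. Given $e>0$, $R\ge1$ and $0<\eta<\frac12$, there are data $(A,E)\in\cX$ and a time $T>0$ such that
\[
\|(A,E)\|_m\le C_me,\qquad\big|\|F\|_{L^2}-e\big|\le\eta e,\qquad\hh_R(T)\ge(1-\eta)\|F\|_{L^2}.
\]
In particular $\|P_{>R/2}F(T)\|_{L^2}\ge(1-\eta)\|F\|_{L^2}$.
\end{theorem}

\begin{theorem}\label{thm2}
There is a dense $G_\de$ subset of $\cX$ on which \eqref{growth} holds.
\end{theorem}

\section{Frequency doubling in a plane wave}\label{doubling}

\subsection{The driven equation}
A \emph{profile} is a pair $b=(\beta_1(v)T_3,\ \beta_2(v)T_1)$ where $\beta_1,\beta_2\in C_c^\infty(0,V)$ have disjoint supports. The connection $b_a(v)dx^a$ is a plane wave. The operators $\nabla^b_a=\pa_a+\ad b_a$ commute with each other. Let $\Delta_b=\nabla^b\cdot\nabla^b$ and $Jf=\int_0^uf\,du'$.

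To a field $W=W_a(u,v,x)dx^a$ which vanishes near $u=0$ we associate the connection
\begin{equation}\label{conn}
(b_a+W_a)dx^a+W_vdv,\qquad W_v=J(\nabla^b\!\cdot W+q),\qquad q=J[W^a,\pa_uW_a].
\end{equation}
It has $\alpha=\pa_uW$, $\rho=\nabla^b\cdot W+q$ and $\cY_u=0$. Substitution in \eqref{null} gives
\[
-\cY_\perp=2\pa_u\pa_vW-\Delta_bW-N_b(W),
\]
where
\begin{multline}\label{N}
N_b(W)_c=\nabla^b_cq+[W_c,q]-2[W_v,\pa_uW_c]\\
+2[W^a,\nabla^b_aW_c]-[W^a,\nabla^b_cW_a]+[W^a,[W_a,W_c]].
\end{multline}
Note that $N_b$ is affine in $b$ and that no derivative of $b$ appears.

The goal of this section is the following result. Its unlabelled norms are those of $L^2((0,U)\times\R^2)$.

\begin{proposition}\label{driven}
Let $e>0$, $0<\eta<1$ and $m,n\ge1$. There are constants $U,C_0$ and a field $Z\in C_c^\infty((0,U)\times\R^2)$, with
\[
\big|\|\pa_uZ\|-e\big|\le\eta e,\qquad\|Z\|\le2^{1-n}e,
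\]
such that for every $\vartheta>0$ there are $V\le C_0$, a profile $b$ and a field $W$ on $[0,U]\times[0,V]\times\R^2$ with these properties.
\begin{enumerate}
\item $W$ is continuous and piecewise $C^1$ in $v$ with values in $H^2_uH^\infty_x$. It has compact support in $x$ and vanishes near $u=0$.
\item $W^0=W|_{v=0}$ is a scalar test function on $(0,U)\times\R^2$ times $T_1dx^2$, and $\big|\|\pa_u^jW^0\|-e\big|\le\eta e$ for $1\le j\le m+1$.
\item $\|\pa_uW|_{v=V}-\pa_uZ\|\le\eta e$.
\item The connection \eqref{conn} satisfies $\|\alpha\|_{L^\infty}+\|\psi\|_{L^2_vL^\infty_{u,x}}\le C_0$ and $\|\cY_\perp\|_{L^1_vL^2_{u,x}}\le\vartheta$.
\end{enumerate}
\end{proposition}

It is essential that $U$ and $C_0$ do not depend on $\vartheta$.

\subsection{The averaged equation}
Fix $k\ge1$. Choose smooth $1$-periodic functions $\beta_1,\beta_2$, supported in $(0,\frac34)$ and $(\frac34,1)$ modulo $1$, such that
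\begin{equation}\label{moments}
\int_0^1\beta_1=1,\qquad\int_0^1\beta_1^2=2k^2,\qquad\int_0^1\beta_2=0,\qquad\int_0^1\beta_2^2=8k^2 .
\end{equation}
This is possible because $2k^2>\frac43$. The average of the equation $\cY_\perp=0$ over a period is
\begin{equation}\label{avg}
2\pa_u\pa_vW-\cL W=N_{\bar b}(W),\qquad\cL=\Delta+2\ad T_3\,\pa_1-M,
\end{equation}
where $\bar b=(T_3,0)$ and $M=2k^2\operatorname{diag}(1,5,4)$ in the basis $T_1,T_2,T_3$. In the rest of this section $\nabla=\nabla^{\bar b}$. The symbol of $-\cL$ is Hermitian and bounded below by $|\xi|^2-2|\xi|+2$. Hence $\cL^{-1}$ gains two derivatives in $x$.

We solve \eqref{avg} on $n$ consecutive $v$-intervals of length $S\de^{-4}$, which we call \emph{stages}. Here $S$ is fixed and $\de\to0$. Put $U=(nS+2)\de^{-4}$ and
\[
\theta=k(u+v),\qquad y=\de^2(u-v)-\de^{-2},\qquad\tau=\de^4v,\qquad X=\de^3x .
\]
Then $|y|\les\de^{-2}$ throughout. Also $y\le-\de^{-2}$ at $u=0$ and $y\ge\de^{-2}$ at $u=U$.

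Let $|\cdot|$ be the norm of $H^2(\R^2_X)$ and let $\|\cdot\|_Y$ be the norm of $H^1([0,U];H^2(\R^2_X))$. Both spaces are algebras, uniformly in $\de$. We set
\[
\cE(W)=\|W\|_Y+\|\pa_uW\|_Y+\|\pa_xW\|_Y .
\]
These norms use the measure $dX$, so that $\|W\|_{L^2_{u,x}}\le\de^{-3}\|W\|_Y$. Fix a smooth cutoff $\zeta(u)$ equal to $0$ for $u\le\frac12$ and to $1$ for $u\ge1$.

\subsection{Construction of an approximate solution}
On the harmonic $e^{ij\theta}$ the operator $\cL_0=2k^2\pa_\theta^2+M$ acts as
\[
2k^2\operatorname{diag}(1-j^2,\ 5-j^2,\ 4-j^2).
\]
Its kernel is thus spanned by $e^{\pm i\theta}T_1dx^a$ and $e^{\pm2i\theta}T_3dx^a$. Let $\Pi$ be the orthogonal projection on the kernel. Our leading term is
\begin{equation}\label{w0}
\bw_0=2\operatorname{Re}(ge^{2i\theta})\,T_3dx^1+2\operatorname{Re}(fe^{i\theta})\,T_1dx^2,
\end{equation}
where $f,g$ are functions of $(\tau,y,X)$ which solve
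\begin{equation}\label{env}
ik\,\pa_\tau f-\pa_y^2f=-g\bar f,\qquad2ik\,\pa_\tau g-\pa_y^2g=-\tfrac12f^2 .
\end{equation}
For each $X$ this system conserves
\[
\int(|f|^2+4|g|^2)\,dy\qquad\text{and}\qquad\int\big(|\pa_yf|^2+|\pa_yg|^2+\operatorname{Re}(g\bar f^2)\big)dy .
\]
The Gagliardo--Nirenberg inequality then bounds $f$ and $g$ in $L^\infty$. Energy estimates for derivatives and moments show that Schwartz data in $(y,X)$ have global Schwartz solutions.

\begin{lemma}\label{approx}
Let $(f,g)$ be such a solution on a stage. Given a Schwartz function of $(y,X)$ with values in $\ker\cL_0$, there is a function $\bw_2(\tau)$ of the same kind, independent of $\de$, which has it as initial value and has the following property. There is a smooth $\bar W$, vanishing for $u\le\frac12$, which solves \eqref{avg} up to an error of $Y$ norm $O(\de^{14})$ and satisfies
\begin{equation}\label{close}
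\cE\big(\bar W-\de^4\zeta(\bw_0+\de^2\bw_2)\big)\les\de^6 .
\end{equation}
Moreover, for all $i,j\ge0$,
\begin{equation}\label{bounds}
\|\pa_u^i\pa_v^j\bar W\|_{H^3_X}+\av y^4|\pa_u^{i+1}\pa_v^j\bar W|+|\pa_u^i\bar q|+|\pa_u^i\bar W_v|\les\de^4 ,
\end{equation}
where $\bar q$ and $\bar W_v$ are obtained from $\bar W$ and $\bar b$ by \eqref{conn}.
\end{lemma}

\begin{proof}
Write $W=\de^4\bW$, $q=\de^6\bq$ and $W_v=\de^4\bV$. We look for formal series in $\de$ whose coefficients are trigonometric polynomials in $\theta$, smooth in $\tau$. The superscripts $\rm m$ and $\rm o$ denote the mean in $\theta$ and the oscillating part.

We require oscillating parts to lie in the Schwartz class $\mathcal S$ in $(y,X)$. We require $\bW^{\rm m},\bq^{\rm m}\in\pa_y^{-1}\mathcal S$ and $\bV^{\rm m}\in\pa_y^{-2}\mathcal S$, where $\pa_y^{-1}=\int_{-\infty}^y$. These classes are preserved by the operations below. Indeed $\pa_y^{-1}\mathcal S$ is an algebra, and $\bV$ enters \eqref{N} only multiplied by $\pa_u\bW\in\mathcal S$.

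We have $\pa_u=k\pa_\theta+\de^2\pa_y$, which is formally invertible on oscillating series, and
\[
2\pa_u\pa_v-\cL=\cL_0-2\de^3\ad T_3\,\pa_{X_1}+\de^4(2k\pa_\theta\pa_\tau-2\pa_y^2)+\de^6(2\pa_y\pa_\tau-\Delta_X).
\]
Decompose $\bW=\bw+\de^2\bz+\de^3\bn$, where $\bw=\Pi\bW$ and $\de^2\bz=\bW^{\rm m}$. The definitions \eqref{conn} become
\begin{align*}
\bq^{\rm m}&=\pa_y^{-1}[\bW^a,\pa_u\bW_a]^{\rm m},&\bq^{\rm o}&=\de^2\pa_u^{-1}[\bW^a,\pa_u\bW_a]^{\rm o},\\
\bV^{\rm m}&=\pa_y^{-1}(\nabla\cdot\bz+\bq^{\rm m}),&\bV^{\rm o}&=\pa_u^{-1}(\nabla\cdot\bW^{\rm o}+\de^2\bq^{\rm o}).
\end{align*}
Observe that $\Pi\,\ad T_3\,\Pi=0$. The three components of \eqref{avg} are therefore
\begin{align*}
M\bz_c&=[\bar b_c,\bq^{\rm m}]+O(\de^2),\qquad \bq^{\rm m}=k\pa_y^{-1}[\bw^a,\pa_\theta\bw_a]^{\rm m}+O(\de^2),\\
\cL_0\bn&=2\ad T_3\,\pa_{X_1}\bw+O(\de),
\end{align*}
and
\begin{multline*}
(2k\pa_\theta\pa_\tau-2\pa_y^2)\bw_c=\Pi\Big([\bar b_c,\de^{-2}\bq^{\rm o}]-2k[\bV,\pa_\theta\bw_c]\\
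+2[\bw^a,[\bar b_a,\bw_c]]-[\bw^a,[\bar b_c,\bw_a]]\Big)+O(\de^2).
\end{multline*}
Here $O(\de^j)$ stands for terms which carry an explicit factor $\de^j$. From now on numerical subscripts and the subscript $i$ indicate the order in $\de$.

Each component of \eqref{w0} has a fixed color, and the $dx^1$ component commutes with $T_3$. Thus $\bq^{\rm m}$, $\de^{-2}\bq^{\rm o}$, $\bz$ and $\bV$ vanish at order zero. For $\bw_0=\mathsf g\,T_3dx^1+\mathsf f\,T_1dx^2$, the last two brackets add up to $-\mathsf f^2T_3dx^1-2\mathsf f\mathsf g\,T_1dx^2$. So at order zero the equation for $\bw$ is exactly \eqref{env}.

At order $i\ge1$, the first two equations express $\bz_i$ and $\bn_i$ through $\bw_i$ and earlier coefficients. The third is then a linear Schr\"odinger system for $\bw_i$ with a Schwartz source. Its lower order terms are multiplications by Schwartz functions and operators $w\mapsto h_1\pa_y^{-2}(h_2w)$ with $h_1,h_2\in\mathcal S$. These are bounded on all polynomially weighted Sobolev spaces, so Duhamel's formula solves the system in $\mathcal S$. We take the given data for $\bw_2$ and zero data for the other $\bw_i$, $i\ge1$.

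At order one there is no source. Hence $\bw_1=0$, and $\bz$, $\bq^{\rm m}$, $\bV^{\rm m}$ all begin at order $\de^2$.

Let $\bar W$ be $\de^4\zeta$ times a truncation of $\bW$ at high order. All coefficients are $O(\de^\infty)$ for $u\le1$, and $J$ costs at most a factor $U\les\de^{-4}$. Therefore $\bar q$ and $\bar W_v$ agree with their formal series, and \eqref{avg} holds, to any prescribed order. The bounds \eqref{bounds} follow. For the last of them note that $\de^4\bV^{\rm m}=O(\de^6\av y)=O(\de^4)$.

Finally, the difference in \eqref{close} consists of Schwartz terms of amplitude $\de^7$, spread over a $u$-length $\de^{-2}$, and mean terms of amplitude $\de^8$, spread over a length $\de^{-4}$. Both have norm $O(\de^6)$.
\end{proof}

\subsection{Stability}
The operator $J$ has norm of order $\de^{-4}$, so a direct perturbation argument fails. We use instead that the linearized sources are localized at the pulse, and that the mass term makes \eqref{avg} elliptic at low frequencies in $u$.

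\begin{lemma}\label{stab}
Let $C_1>0$ and let $\de$ be sufficiently small. Suppose that data for $W$ at the start $v_0$ of a stage vanish for $u\le\frac12$ and satisfy $\cE(W-\bar W)\le C_1\de^6$. Then \eqref{avg} has a solution with these data on the whole stage, continuous in the norm $\cE$, and $\cE(W-\bar W)\le C_2\de^6$ with $C_2$ independent of $\de$.
\end{lemma}

\begin{proof}
All functions below vanish for $u\le\frac12$. Let $Q(B)=\av{-\cL B,B}_{H^2_X}$, which is comparable to $|B|^2+|\pa_xB|^2$. We have the identity
\begin{multline}\label{energy}
\pa_v\big(|\pa_uB|^2+\tfrac12Q(B)\big)+\pa_u\big(|\pa_vB|^2+\tfrac12Q(B)\big)\\
=\av{(2\pa_u\pa_v-\cL)B,\ (\pa_u+\pa_v)B}_{H^2_X}.
\end{multline}

We begin with local existence at fixed $\de$. After a Fourier transform in $x$, the linear equation is an ordinary differential equation in $v$ with bounded generator. Apply \eqref{energy} to $B$ and $\pa_uB$ with the weight $e^{-u}$. This bounds $\sup_v\cE(B)$ and $\|\pa_vB\|_{L^2_vY}$ by the data and the $L^2_vY$ norm of the source. Since
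\[
\nabla q=[W^a,\nabla W_a]+2J[\nabla W^a,\pa_uW_a],
\]
the map $N_{\bar b}$ is Lipschitz on bounded sets from the norm $\cE$ to $Y$. A contraction argument gives a solution which continues as long as $\cE(W)$ stays bounded.

Let $r=W-\bar W$, $\cE=\cE(r)$ and $\cF=\cE+\|\pa_vr\|_Y+\de^{10}$. We make the bootstrap assumption $\cE\le\de^5$ on $[v_0,v_1]$.

\emph{Step 1: the charge.} We have
\[
q-\bar q=[\bar W^a,r_a]+J\iota,\qquad\iota=2[r^a,\pa_u\bar W_a]+[r^a,\pa_ur_a].
\]
By \eqref{bounds} and the bootstrap assumption,
\begin{equation}\label{weight}
\|\av y\pa_u\bar W\|_Y+\|\av y\pa_uW\|_Y\les\de^3 .
\end{equation}
Hence $\int\av y|\iota|\,du\les\de^3\cE$. At fixed $v$ we have $|u-u'|\les\de^{-2}\av y\av{y'}$. It follows that
\begin{equation}\label{iota}
\|\iota\|_Y\les\de^4\cE,\qquad|J\iota|\les\de^3\cE,\qquad\|J\iota\|_Y\les\de\cE,\qquad|J^2\iota|\les\de\av y\cE .
\end{equation}
The equation for $r$ can be written as
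\begin{equation}\label{eqr}
(2\pa_u\pa_v-\cL)r=\nabla J\iota+\Theta,\qquad\Theta=-2[W_v-\bar W_v,\pa_uW]+\Theta'.
\end{equation}
Here $\Theta'$ consists of $\nabla[\bar W^a,r_a]$, $[r,\bar q]$, $[W,q-\bar q]$, $-2[\bar W_v,\pa_ur]$, the differences of the terms in the second line of \eqref{N}, and the error of $\bar W$. By \eqref{bounds} and \eqref{iota}, $\|\Theta'\|_Y\les\de^4\cF$.

\emph{Step 2: the potential.} Integrating \eqref{eqr} in $u$ gives $\cL Jr=2\pa_vr-\nabla J^2\iota-J\Theta$. Therefore
\[
W_v-\bar W_v=2\nabla\cdot\cL^{-1}\pa_vr+\Big(J^2\iota-\nabla\cdot\cL^{-1}(\nabla J^2\iota+J\Theta)+J[\bar W^a,r_a]\Big).
\]
The first term has $Y$ norm $O(\cF)$, and multiplication by $\pa_uW$ has norm $O(\de^4)$ on $Y$. The expression in parentheses and its $u$-derivative are bounded, at each $u$, by $C\de\av y\cE+C\de^{-2}\|\Theta\|_Y$. With \eqref{weight} we obtain $\|\Theta\|_Y\les\de^4\cF+\de\|\Theta\|_Y$. Thus
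\[
\|\Theta\|_Y\les\de^4\cF .
\]

\emph{Step 3: removal of $\nabla J\iota$.} Put $B=r+\cL^{-1}\nabla J\iota$. Then
\[
(2\pa_u\pa_v-\cL)B=\Theta+2\cL^{-1}\nabla\pa_v\iota .
\]
By \eqref{eqr}, with the contracted indices omitted,
\[
\pa_v\iota=2[\pa_vr,\pa_u\bar W]+2[r,\pa_u\pa_v\bar W]+[\pa_vr,\pa_ur]+\tfrac12[r,\cL r+\nabla J\iota+\Theta].
\]
In the terms containing $\Delta r$ and $\pa_xJ\iota$ we move one $x$-derivative outside the bracket. This gives $\pa_v\iota=\iota_0+\pa_1\iota_1+\pa_2\iota_2$, with
\[
\|\iota_j\|_Y\les\de^4\cF,\qquad\int|\iota_j|\,du\les\de^3\cF .
\]
Since $\cL^{-1}\nabla\pa_x$ is bounded, we conclude that
\begin{equation}\label{B}
\|(2\pa_u\pa_v-\cL)B\|_Y\les\de^4\cF,\qquad\cE(B-r)\les\de\cE,\qquad\|\pa_v(B-r)\|_Y\les\de\cF .
\end{equation}
The operator $J$ only involves smaller values of $u$. So \eqref{B} also holds, with the same constants, when all norms are restricted to an interval $[0,U']\subset[0,U]$.

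\emph{Step 4: the energy estimate.} Let $I(p)$ be the integral of
\[
\sum_{i\le1}\big(|\pa_u^iB|^2+|\pa_u^i\pa_{u,v,x}B|^2\big)
\]
over the part of $[0,U]\times[v_0,v_1]$ where $u+v\le p$. Integrate \eqref{energy}, for $B$ and $\pa_uB$, over this set. The flux through $u+v=p$ is comparable to $I'(p)$, and the other outgoing fluxes are nonnegative. By \eqref{B} their sum is at most $C\de^{12}+C\de^4I(p)$. As $p$ ranges over an interval of length $O(\de^{-4})$, Gronwall's lemma gives $I\les\de^8$. The flux through $v=v_1$ is then $O(\de^{12})$. Hence $\cE\les\de^6$ at $v_1$, which improves the bootstrap assumption.
\end{proof}

\subsection{Proof of Proposition \ref{driven}}
\emph{Step 1: the envelopes.} Fix $\chi\in C_c^\infty(\R^3)$ with $2\|\chi\|^2_{L^2}=e^2$. Solve \eqref{env} starting from
\[
k=1,\qquad f=\chi(y/\ell,\ell^{1/2}X),\qquad g=0 .
\]
After each $\tau$-interval of length $S$ replace $(f,g,k)$ by $(g,0,2k)$. We claim that, for suitable $S$ and $\ell$, the value of $2k^2\|f\|_{L^2}^2$ after $n$ such steps is as close to $e^2$ as we wish.

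If the terms $\pa_y^2$ are dropped, the solution with data $(f_0,0)$ is
\[
f=f_0\operatorname{sech}\frac{|f_0|\tau}{2k},\qquad g=\frac{if_0^2}{2|f_0|}\tanh\frac{|f_0|\tau}{2k},
\]
where $|f_0|$ is the pointwise modulus. For this system the claim follows by dominated convergence as $S\to\infty$, independently of $\ell$. Fix such an $S$.

The explicit solutions are smooth and bounded uniformly in $\ell$. They solve \eqref{env} up to an error $O(\ell^{-2})$ in $L^2$. Let $(\dot f,\dot g)$ be their difference from the true solution. In the derivative of $\|\dot f\|_{L^2}^2+4\|\dot g\|_{L^2}^2$ the cubic terms cancel, as they do in the conservation law. So the difference is $O(\ell^{-2})$ in $L^2$ by Gronwall's lemma. This proves the claim, and we fix $\ell$.

\emph{Step 2: joining the stages.} Let $\pi_3$ be the projection on the color $T_3$, and let
\[
\mathcal T_\mu=\pi_3+e^{-\mu J}(1-\pi_3),\qquad\mu\ge0 .
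\]
For fixed $\de$ and $W$ we have $\cE(\mathcal T_\mu W-\pi_3W)\to0$ as $\mu\to\infty$. To see this, extend $W$ beyond $u=U$ and conjugate by $e^{-u}$. Then $e^{-\mu J}$ becomes the Fourier multiplier $\exp(-\mu/(1+i\omega))$, which is bounded by one and tends to zero pointwise.

Start from $W=\de^4\bw_0$ at $v=0$, with zero data for $\bw_2$, and apply Lemmas \ref{approx} and \ref{stab}. At the end of the stage apply $\mathcal T_\mu$ with $\mu=\mu(\de)$ large. The result is
\[
\de^4\zeta\,\pi_3(\bw_0+\de^2\bw_2)+O(\de^6)
\]
in the norm $\cE$. Its main term has color $T_3$ and phase $2\theta$.

The exchange $x^1\leftrightarrow x^2$, combined with the automorphism $T_1\leftrightarrow T_3$, $T_2\mapsto-T_2$, preserves \eqref{YM} and the class of profiles. After this symmetry our field is admissible in Lemmas \ref{approx} and \ref{stab}, with $(f,g,k)$ replaced by $(g,0,2k)$ and with $\pi_3\bw_2$ as the new datum for $\bw_2$. We can thus perform $n$ stages, conjugating every second one by the symmetry.

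The final field is $\de^4\zeta$ times a single real harmonic, of frequency $2^n$ in $u$ and with a Schwartz envelope, up to $O(\de^5)$ in the norm $\cE$. In $H^1_uL^2_x$ this error is $O(\de^2)$. Let $Z$ be the harmonic, cut off near $u=0$, near $u=U$ and at large $x$. Since $du\,dx=\de^{-8}dy\,dX$, we have
\[
\big\|\pa_u^j\big(2\de^4\operatorname{Re}(fe^{i\theta})\big)\big\|^2_{L^2_{u,x}}\to2k^{2j}\|f\|^2_{L^2}\qquad\text{as }\de\to0 .
\]
By Step 1, the bounds on $Z$ and properties (2) and (3) hold with room to spare for small $\de$. We now fix $\de$, and with it $U$, $Z$ and the numbers $\mu$.

Next we realize each $\mathcal T_\mu$ by an evolution. At the end $v_1$ of a stage insert an interval of length $h\le1$, shifting the later stages. On it set $W(v)=\mathcal T_{\mu(v-v_1)/h}W(v_1)$. To this interval we assign, in place of \eqref{moments}, periodic functions with
\[
\beta_2=0,\qquad\int_0^1\beta_1=0,\qquad\int_0^1\beta_1^2=2\mu/h .
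\]
Since $2\pa_u\pa_vW=(2\mu/h)(\ad T_3)^2W$, the corresponding averaged equation holds with the error $-\Delta W-N_0(W)$. The total length $V$, the quantity $\sup_v\cE(W)$, and the integral in $v$ of the mean of $|b|^2$ are bounded independently of $h$.

\emph{Step 3: return to a plane wave.} Mollify $W$ in $x$ and cut it off at large $|x|$. This gives the regularity in (1), because $\pa_vW=\frac12J(\cL W+N_{\bar b}(W))$ on the stages. It keeps $\sup_v\cE(W)$ bounded. On the stages it creates an error in \eqref{avg} which tends to zero in $L^1_vL^2_{u,x}$ as the regularization is removed, by the continuity of $N_{\bar b}$. Fix the regularization so that this error is below $\vartheta/3$ and (2), (3) persist. Then fix $h$ so that the inserted intervals contribute less than $\vartheta/3$.

On each of the $2n$ intervals, with left endpoint $v_0$, take the assigned periodic functions at the argument $\nu(v-v_0)$. Here $\nu$ is large and is chosen so that the interval contains a whole number of periods. This defines a profile $b$. The difference between $\Delta_bW+N_b(W)$ and its average has the form
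\[
\sum_{i=1}^4c_i(\nu(v-v_0))\,G_i(W).
\]
The $c_i$ are $\beta_1,\beta_2,\beta_1^2,\beta_2^2$ minus their means, and $G_i(W)\in C^1_vH^1_uH^\infty_x$. Let $\tilde c_i$ be the periodic primitive of $c_i$ which vanishes at $0$. Replace $W$ by
\[
W+\frac1{2\nu}\sum_i\tilde c_i(\nu(v-v_0))\,JG_i(W).
\]
The correction is $O(\nu^{-1})$ in $H^2_uH^\infty_x$ and vanishes at the endpoints. It cancels the oscillating terms up to $O(\nu^{-1})$. Thus $\|\cY_\perp\|_{L^1_vL^2_{u,x}}\le\vartheta$ for large $\nu$.

Finally, $\cE(W)$ controls $W$, $\pa_uW$, $\pa_xW$ and $q$ in $L^\infty$. Hence $|\alpha|\le C$ and $|\psi|\le C(1+|b|)$ pointwise, where $C$ and $\int|b|^2dv$ are bounded independently of $\vartheta$. This proves (4). \qed

\section{Plane waves as mean fields}\label{beam}

Fix a profile $b$. Up to a gauge transformation, the plane wave $b_adx^a$ equals $-x^ab_a'(v)\,dv$. We now generate a localized version of this potential by an oscillating beam. Let $\ep$ be a small parameter and introduce the boosted coordinates
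\[
s=\ep^2u,\qquad w=\ep^{-2}v .
\]
The formulas \eqref{null} and \eqref{noether} keep their form in $(s,w,x)$.

\begin{proposition}\label{lens}
There are real Schwartz functions $\Phi^1,\Phi^2$ on $\R^2$, with $\pa_c\Phi^a(0)=\de^a_c$, for which the following holds. Let $\kappa>0$ and
\[
\Phi^a_\kappa(x)=\kappa^{-1}\Phi^a(\kappa x),\qquad\phi_\kappa=-\Phi^a_\kappa(x)\,b_a'(v).
\]
Then there is a connection
\[
\cA^\ep=\sum_{i=1}^{20}\ep^i\big(a^{(i)}_c\,dx^c+a_w^{(i)}dw\big)
\]
whose coefficients do not depend on $\ep$. They are trigonometric polynomials in $w$, smooth in $(s,v)$, Schwartz in $x$, and supported in a compact subset of $0<v<V$. Moreover:
\begin{enumerate}
\item $\cY_s$, $\cY_w$, $\cY_\perp$ and their derivatives in $(s,w)$ are $O(\ep^{21})$ in $\mathcal S(\R^2)$, for $s$ in bounded sets.
\item $a^{(1)}_w=0$, and $a_\perp^{(1)}=\operatorname{Re}(e^{iw}\Psi(s,v,x))$ with $2i\pa_s\Psi=\Delta\Psi$.
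\item $a^{(2)}_w=\phi_\kappa$ at $s=0$.
\end{enumerate}
\end{proposition}

\begin{proof}
Let $\xi_1=(1,0)$, $\xi_2=(1,1)$ and $\xi_3=(0,1)$. Let $\chi$ be a real Schwartz function with $\chi(0)=1$ and spectrum in $|\xi|\le\frac1{100}$. Define the divergence free fields
\[
P=\pa^*(\chi\sin\xi_1\!\cdot x),\qquad Q=\pa^*(\chi\sin\xi_2\!\cdot x),\qquad\pa^*=(-\pa_2,\pa_1).
\]
The spectrum of $P\cdot Q$ avoids the origin, and $P\cdot Q(0)=1$. So $\Phi=\Delta^{-1}(P\cdot Q)$ is a non-constant Schwartz function. We first construct a connection with $a_w^{(2)}=c(v)\Phi T_3$ at $s=0$, for a given test function $c$.

Say that an $\mathfrak{su}(2)$-valued function has \emph{type $i$} if, for $j=1,2,3$, its $T_j$ component has compact spectrum within distance $i/100$ of $\xi_j+2\mathbb Z^2$. The sum of two different $\xi_j$ equals the third modulo $2\mathbb Z^2$. Hence the bracket of types $i$ and $i'$ has type $i+i'$. For $i\le20$ the spectrum of a function of type $i$ avoids the origin, so $\Delta$ is invertible on such functions.

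Let $\tilde c$ be a cutoff equal to one on the support of $c$. Define $a^{(1)}$ by (2) and
\[
a_\perp^{(1)}\big|_{s=0}=c(v)P\cos w\;T_1+\tilde c(v)Q\sin w\;T_2 .
\]
It has type 1, is divergence free, and solves the equations at order $\ep$.

On our coefficients the derivative in $w$ acts as $\pa_w+\ep^2\pa_v$. We impose $\cY_s=\cY_\perp=0$ everywhere and $\cY_w=0$ at $s=0$. At order $\ep^i$, and on the harmonic $e^{ijw}$, this reads
\begin{align*}
\pa_s(\pa_sa_w-\dv a_\perp)&=S_1,\\
2ij\,\pa_sa_\perp-\Delta a_\perp-\pa_x(\pa_sa_w-\dv a_\perp)&=S_2,\\
\Delta a_w-ij(\pa_sa_w+\dv a_\perp)&=S_3\qquad\text{at }s=0 .
\end{align*}
The sources depend on lower orders and have type equal to the order. The first equation says that
\[
\pa_sa_w=\dv a_\perp+\int_0^sS_1+\varrho(v,x),
\]
with $\varrho$ free. The second is then an equation for $a_\perp$ alone.

If $j\ne0$, take $a_\perp=a_w=0$ at $s=0$ and $\varrho=iS_3/j$, and solve the Schr\"odinger equation for $a_\perp$. If $j=0$, take $\varrho=0$ and $a_w|_{s=0}=\Delta^{-1}S_3$, and find $a_\perp$ by inverting $\Delta$. In both cases the type and the support in $v$ are preserved. By \eqref{noether}, $\cY_w$ also vanishes through order $20$ for all $s$.

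At order two,
\[
S_3=[a^{(1)a},\pa_wa^{(1)}_a]\big|_{s=0}=c\,P\cdot Q\;T_3,
\]
which does not depend on $w$. Thus $a^{(2)}_w=c\,\Phi T_3$ at $s=0$, as we wanted.

The construction works equally well after a rigid motion or a dilation of the plane, and after a cyclic permutation of the colors. By a rigid motion and a multiplication of $P$ by a constant we can give $\pa\Phi(0)$ any prescribed value. This defines $\Phi^1$ and $\Phi^2$. Replacing $P,Q$ by $\kappa P(\kappa x),Q(\kappa x)$ replaces $\Phi$ by $\kappa^{-1}\Phi(\kappa x)$. We obtain in this way two connections, corresponding to $-\beta_1'\Phi^1_\kappa T_3$ and $-\beta_2'\Phi_\kappa^2T_1$. Their supports in $v$ can be taken disjoint, and $\cA^\ep$ is their sum.
\end{proof}

In the coordinates $(u,v,x)$, for bounded $s$ and in $\mathcal S(\R^2)$, we have
\begin{equation}\label{lenssize}
\begin{gathered}
\cA^\ep_\perp=O(\ep),\qquad\cA^\ep_v=O(1),\qquad\alpha^\ep=O(\ep^3),\qquad\psi^\ep=O(\ep),\\
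\cA^\ep_v|_{u=0}=\phi_\kappa+O(\ep).
\end{gathered}
\end{equation}

\section{Proof of Theorem \ref{thm1}}\label{transfer}

It suffices to obtain the conclusions with $\eta$ replaced by an absolute multiple of $\eta$. Choose $n$ with $2^{-n}R\le\eta$, and apply Proposition \ref{driven} with $e'=2^{-1/4}e$ in place of $e$. This fixes $U$, $C_0$ and $Z$. The remaining parameters are chosen in the following order:
\[
\vartheta\ \text{(and with it $V,b,W$)},\qquad\kappa,\qquad K\ge1,\qquad\ep .
\]
In \eqref{coord} we take
\[
\la^2=K\ep^{-2}.
\]
Unless we say otherwise, implicit constants may depend on all parameters except $\ep$, and $o(1)$ refers to $\ep\to0$.

\subsection{The initial data}
On $\Sigma_0$ we have $u=-z/\sqrt2$, $v=z/(\sqrt2\la^2)$, $w=z/(\sqrt2K)$ and $s=-Kv$. The data consist of three parts.

\emph{The pulse.} In $z<0$ take
\begin{equation}\label{pulse}
A=\la^{-1}W^0_a\,d\tilde x^a,\qquad E=(\sqrt2\la)^{-1}\pa_uW^0_a\,d\tilde x^a+\la^{-2}(\dv W^0)\,dz ,
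\end{equation}
where $\dv$ is taken in $x$. These data are abelian and compactly supported, and they satisfy the constraint. Their null components are $\alpha=\pa_uW^0$, $\rho=\dv W^0$ and $\sigma=\pa^*\!\cdot W^0$. Since $d\tilde x\,dz=\sqrt2\la^2du\,dx$, Proposition \ref{driven}(2) gives
\[
\|(A,E)\|_m\le C_m'e+o(1),\qquad\|F\|_{L^2}=2^{1/4}\|\pa_uW^0\|+o(1),
\]
with $C_m'$ depending only on $m$.

\emph{The beam.} In $z>0$ take the data induced by $\cA^\ep$. A term of amplitude $\ep^j$ in these data decays rapidly for $|\tilde x|\gg\la$ and is supported in $z\les\la^2$. Its $L^p$ norm is thus $O(\ep^{j-4/p})$. The inertial components of $A$ and $E$, and all their derivatives, have amplitude $O(\ep^2)$. So all norms $\|\cdot\|_j$ are bounded, and $\|A\|_{L^3}=o(1)$.

To see that the norms are in fact small we make a change of gauge. Write $a_w^{(2)}=\bar a+\pa_w\gamma$, where $\bar a$ is the mean in $w$ and $\gamma$ has mean zero. After the gauge transformation $\exp(\ep^2\gamma)$,
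\[
A=\frac\ep\la\,a^{(1)}_c\,d\tilde x^c+\frac{\ep^2\bar a}{\sqrt2K}\,dz+O(\ep^3).
\]
Then $\pa_zA$ and $E$ both equal
\[
\frac{\ep}{\sqrt2K\la}\,\pa_wa^{(1)}_c\,d\tilde x^c+O(\ep^3),
\]
while $\pa_{\tilde x}A=O(\ep^3)$. The norm of $\Psi(s,v,\cdot)$ in $L^2_x$ does not depend on $s$. In this gauge, therefore,
\[
\|(A,E)\|_m+\|F\|_{L^2}\le C\,\frac{\ep\la}{K}+o(1)=CK^{-1/2}+o(1),
\]
\emph{with $C$ independent of $K$}. We choose $K$ so that $CK^{-1/2}\le\eta e$.

\emph{The correction.} The pulse and the beam have disjoint supports. By Proposition \ref{lens}(1) their sum satisfies the constraint up to $O(\ep^{19})$ in $L^{6/5}$ and in every $H^j$. Lemma \ref{constraint} gives a correction $E'$ which is $O(\ep^{19})$ in every $H^j$.

The corrected data, transformed by $\exp(\ep^2\gamma)$, satisfy the first two assertions of the theorem. The third assertion is gauge invariant, so we prove it for the untransformed data. Let $\cA$ be their global solution. We put it in the gauge $\cA_u=0$ by a transformation equal to the identity on $\Sigma_0$. The data lie in $H^\infty$, so $\cA$ is a smooth function of $(u,v)$ with values in $H^\infty_x$.

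\subsection{The region $u\le0$}

\begin{lemma}\label{left}
On $\{u=0,\ 0\le v\le V\}$, the quantities $\cA_\perp$, $\cA_v-\phi_\kappa$ and $\psi$ tend to zero in $L^2_{v,x}$ as $\ep\to0$.
\end{lemma}

\begin{proof}
We use \eqref{diff} with $\bar\cA=\cA^\ep$ in the region $-\la^2v\le u\le0$, $0\le v\le V$. Its sections have length $O(\ep^{-2})$ in $u$. In this proof $|\cdot|$ is the norm of $H^2(\R^2_x)$. On $\Sigma_0$ we have $r=0$, while $|\dot\alpha|+|\dot\psi|$ is $O(\ep^{16})$ in $L^2_u\cap L^\infty_u$.

Let $\Lambda=|\log\ep|^{1/2}$, let $\Gamma$ be a large constant, and set
\[
\|f\|^2=\int_{-\la^2v}^0e^{-\Gamma\Lambda\ep^2u}|f|^2du,\qquad\mathsf a(v)=\|\dot\alpha\|,\qquad\mathsf p(v)=\ep\|\dot\psi\| .
\]
The weight decreases in $u$ and lies between $1$ and $\ep^{-o(1)}$. Hence the primitive of $f$ which vanishes on $\Sigma_0$ has norm $\les\ep^{-2}\|f\|$ and supremum $\les\ep^{-1}\|f\|$. For small $\ep$, the constants here and below do not depend on $\Gamma$. Under the bootstrap assumption $\mathsf a\le\ep^2$ we get
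\begin{equation}\label{rb}
\begin{aligned}
\|r_\perp\|&\les\ep^{-2}\mathsf a,&\qquad\sup_u|r_\perp|&\les\ep^{-1}\mathsf a\le\ep,\\
\|r_v\|&\les\ep^{-3}\mathsf p,&\sup_u|r_v|&\les\ep^{-2}\mathsf p .
\end{aligned}
\end{equation}
Move the connection terms in \eqref{diff} to the right, so that
\[
2\pa_v\dot\alpha-\pa\dot\rho-\pa^*\dot\sigma=f_1,\qquad\pa_u\dot\psi-(\dv\dot\alpha,\ \pa^*\!\cdot\dot\alpha)=f_2 .
\]
By \eqref{lenssize} and \eqref{rb},
\[
\|f_1\|\les\mathsf a+\mathsf p+\|[r_\perp,\psi^\ep]\|+\ep^{15},\qquad\|f_2\|\les\ep\,\mathsf a+\ep^{15}.
\]

The remaining bracket needs a better bound than \eqref{rb} provides. Since $\dot\alpha=\pa_ur_\perp$, integrating the second equation in $u$ controls the divergence and the curl of $r_\perp$. Thus
\[
\|\pa_xr_\perp\|\les\ep^{-1}(\mathsf a+\mathsf p+\ep^{10}).
\]
For functions on $\R^2$, a splitting at the frequencies $\ep$ and $1$ gives
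\[
\|\av x^{-2}f\|_{L^2}\les\ep\|f\|_{L^2}+\Lambda\|\pa_xf\|_{L^2}.
\]
Apply this to $r_\perp$ and its derivatives of order at most two. Since $\psi^\ep=O(\ep)$ in $\mathcal S(\R^2)$, we obtain
\[
\|[r_\perp,\psi^\ep]\|\les\Lambda(\mathsf a+\mathsf p+\ep^{10}).
\]

The weighted energy identity in $H^2_x$ now yields
\[
\mathsf a(v)^2+\frac12\int_0^v|\dot\psi|^2\big|_{u=0}+\frac{\Gamma\Lambda}2\int_0^v\mathsf p^2\le C\ep^{20}+C\Lambda\int_0^v(\mathsf a^2+\mathsf p^2+\ep^{20}).
\]
Take $\Gamma=4C$. Since $e^{C\Lambda V}=\ep^{-o(1)}$, Gronwall's lemma bounds the left side by $O(\ep^{18})$. This closes the bootstrap. By \eqref{rb}, $r$ and $\dot\psi$ tend to zero in $L^2_{v,x}$ on $u=0$. The lemma follows from \eqref{lenssize}.
\end{proof}

\subsection{The region $u\ge0$}
We define a comparison connection $\bar\cA$ on $\Omega$. In the thin wedge $v<0$ let
\[
\bar\cA_\perp=W^0,\qquad\bar\cA_v=\int_{-\la^2v}^u\dv W^0\,du' .
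\]
There $\bar\cY_u=0$, and $\bar\cY_\perp=\Delta W^0$ has norm $O(\la^{-2})$ in $L^1_vL^2_{u,x}$. On $\Sigma_0\cap\Omega$ we have $r=0$ by \eqref{pulse}. The differences $\dot\alpha$ and $\dot\psi$ there come only from $E'$, and are $o(1)$ in $L^2$.

For $v\ge0$, apply to the connection \eqref{conn} the gauge transformation
\[
\mathcal G=\exp\big((x^a+\Phi^a_\kappa(0))\,b_a(v)\big).
\]
Since $b_1$ and $b_2$ have disjoint supports, the result is
\[
\Ad_{\mathcal G}(W_adx^a+W_vdv)-(x^a+\Phi_\kappa^a(0))\,b_a'\,dv .
\]
We define $\bar\cA$ by replacing the last term with $\phi_\kappa dv$. This does not change $\bar\alpha$, $\bar\psi$ or $\bar\cY_u=0$. It changes $\bar\cY_\perp$ by $O(\kappa)$, because $\Phi^a_\kappa(x)-\Phi_\kappa^a(0)-x^a=O(\kappa|x|^2)$ and $W$ has compact support. We choose $\kappa$ so that this change is at most $\vartheta$ in $L^1_vL^2_{u,x}$.

Note that $\mathcal G=1$ near $v=0$ and near $v=V$. In particular $\bar\alpha$ is continuous across $v=0$. On $u=0$ we have $\bar\cA_\perp=0$, $\bar\cA_v=\phi_\kappa$ and $\bar\psi=0$. Lemmas \ref{compare} and \ref{left} therefore give
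\begin{equation}\label{final}
\int_{\Sigma_T\cap\Omega}|\dot\alpha|^2\,du\,dx+\int_\Omega|\dot\psi|^2\le C(U,C_0)\,\vartheta^2+o(1).
\end{equation}
The constant does not depend on $\vartheta$. We choose $\vartheta$ so that $C(U,C_0)\vartheta^2\le(\eta e')^2$.

On $\Sigma_T\cap\Omega$ we have $v=V-\la^{-2}u$, so $\bar\alpha$ converges there to $\pa_uW|_{v=V}$ in $L^2_{u,x}$. By Proposition \ref{driven}(3),
\begin{equation}\label{alphaZ}
\|\alpha-\pa_uZ\|_{L^2(\Sigma_T\cap\Omega,\ du\,dx)}\le2\eta e'+o(1).
\end{equation}

\subsection{Conclusion}
The quantities $\la^{-1}\alpha_a=(F_{t\tilde x^a}-F_{z\tilde x^a})/\sqrt2$ are two orthonormal components of $F(T)$. In \eqref{defh} let $\mathcal Z_3$ equal $-\sqrt2\la^{-1}Z_a$ in these components, and let all other entries of $\mathcal Z$ vanish. Then
\[
D^j\mathcal Z_j=\la^{-1}\big(\pa_uZ-\la^{-2}[\cA_v,Z]\big).
\]
The bracket is negligible. Indeed $\bar\cA_v$ is bounded on the support of $Z$. Moreover $du=\la^2|dv|$ on $\Sigma_T$, so that
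\[
\int_{\Sigma_T\cap\Omega}|r_v|^2du\,dx\les\la^2\Big(\int_{\{u=0\}\cap\Omega}|r_v|^2dv\,dx+\int_\Omega|\dot\rho|^2\Big)\les\la^2
\]
by \eqref{final}. Hence $\la^{-2}[\cA_v,Z]=o(1)$ in $L^2_{u,x}$.

Using \eqref{alphaZ} and $R\|Z\|\le2\eta e'$, we conclude that
\[
\hh_R(T)\ge2^{1/4}\,\frac{\av{\alpha,\pa_uZ}_{L^2_{u,x}}}{\|\pa_uZ\|+\sqrt2R\|Z\|}-o(1)\ge(1-C\eta)e-o(1),
\]
with an absolute constant $C$. Taking $\ep$ small proves Theorem \ref{thm1}. \qed

\section{Application to generic solutions}

\begin{lemma}\label{lsc}
Let $(A_j,E_j)$ and $(A,E)$ belong to $\cX$. Suppose that $(A_j,F_j)\to(A,F)$ in $L^2_{loc}$ at time zero. Then $\liminf_j\hh_R^{(j)}(t)\ge\hh_R(t)$ for all $t$ and $R$.
\end{lemma}

\begin{proof}
In the temporal gauge $\pa_t(A_j-A)=E_j-E$. The difference $F_j-F$ solves the evolution part of the covariant Maxwell system of $A_j$, with a source bounded by $C|A_j-A||F|$. The connection terms of this system are skew-symmetric, and $F$ is locally bounded. The energy inequality on truncated cones then shows that $(A_j,F_j)(t)\to(A,F)(t)$ in $L^2_{loc}$. So each quotient in \eqref{defh} converges, and their supremum is lower semicontinuous.
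\end{proof}

\begin{proof}[Proof of Theorem \ref{thm2}]
Let $\mathcal U_n\subset\cX$ be the set of data for which $R^{1/n}\hh_R(t)>n$ for some $t>0$ and some $R\ge1$. It is open by Lemma \ref{lsc}. We show that it is dense.

Fix $(A_0,E_0)\in\cX$, $m\ge2$ and $e>0$. Theorem \ref{thm1}, with $R$ large, gives $(A_1,E_1)\in\mathcal U_n$ with $\|(A_1,E_1)\|_m\le C_me$. Let $(A_1^p,E_1^p)$ be its translate by $p\in\R^3$. The pair $(A_0+A_1^p,\ E_0+E_1^p)$ violates the constraint by
\[
d_p=\sum_j\big([(A_0)_j,(E_1^p)_j]+[(A_1^p)_j,(E_0)_j]\big).
\]
This tends to zero in $L^{6/5}\cap H^m$ as $|p|\to\infty$, as one sees by approximating the factors by test functions. Lemma \ref{constraint} produces elements of $\cX$ within $C_me+o(1)$ of $(A_0,E_0)$ in the norm $\|\cdot\|_m$.

Translated back by $-p$, these data converge to $(A_1,E_1)$ in $H^2_{loc}$. The set $\mathcal U_n$ is invariant under translations. By Lemma \ref{lsc} our data thus belong to $\mathcal U_n$ for large $p$. Since $m$ and $e$ were arbitrary, $\mathcal U_n$ is dense.

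By Baire's theorem $\bigcap_n\mathcal U_n$ is a dense $G_\de$ set. On it, \eqref{hs} shows that $\sup_{t>0}\|F(t)\|_{\dot H^s_A}=\infty$ for $0<s\le1$. The same follows for $s>1$ by interpolation with the conserved $L^2$ norm. These norms are bounded on bounded time intervals, so we obtain \eqref{growth} as $t\to+\infty$. To include $t\to-\infty$, intersect this set with its image under $(A,E)\mapsto(A,-E)$.
\end{proof}

\section{Open questions}

Our argument gives no rate of growth. It also leaves open whether $\|F(t)\|_{L^\infty}$, the quantity estimated in \cite{EM} and \cite{KR}, can be unbounded. The pulses constructed here are very wide, so their amplitude stays small while their frequency grows. To make the amplitude large one would have to focus them again at a controlled cost in energy.

In Theorem \ref{thm1} almost all the energy moves to a prescribed finite frequency. In Theorem \ref{thm2} the portions of energy which reach higher and higher frequencies may tend to zero. We do not know whether a single solution can send a fixed amount of energy to infinite frequency.

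Finally, the beams which drive the cascade come from far away, and the topology of $\cX$ does not penalize this. With the weight $|x|^{1+}$ in the energy norms, solutions decay \cite{WYY}. It would be interesting to find the smallest weight which rules out \eqref{growth}.

\end{document}
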